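\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\H{\mathcal H}
\def\Om{\Omega}
\def\pa{\partial}
\def\e{\varepsilon}
\def\de{\delta}
\def\cc{\subset\subset}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Alexandrov's theorem for arbitrary norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for \emph{every} norm, crystalline ones included, the volume-constrained critical points of the anisotropic perimeter among sets of finite perimeter are finite unions of Wulff shapes with equal radii. For convex integrands that are not even we reach the same conclusion if the integrand is elliptic, or if the set is a bounded Lipschitz domain or a bounded local minimizer.
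\end{abstract}

\maketitle

\section{Introduction}

\subsection{Sets of finite perimeter and the Wulff problem}
The Wulff problem describes the equilibrium shape of a crystal. Let $n\ge1$ and let $F:\R^{n+1}\to[0,\infty)$ be a \emph{convex integrand}, that is, a convex, positively one-homogeneous function vanishing only at the origin. Set
\[
P_F(\Om)=\int_{\pa^*\Om}F(\nu_\Om)\,d\H^n\,,\qquad K=\big\{x:x\cdot\nu\le F(\nu)\ \ \forall\nu\big\}\,.
\]
We call the interior of $c+rK$ a \emph{Wulff shape of radius $r$}. Among sets of finite perimeter, Wulff shapes are the only minimizers of $P_F$ at fixed volume \cite{Ta,FM}. This requires neither smoothness nor strict convexity of $F$, and so it covers the \emph{crystalline} case, in which $K$ is a polytope. Can the critical points be described in the same generality?

For smooth boundaries the answer is due to Alexandrov \cite{Al} when $F$ is the Euclidean norm, and to He, Li, Ma and Ge \cite{HLMG} when $F$ is smooth and elliptic. Morgan \cite{Mo} treated closed planar curves without assuming ellipticity. Delgadino and Maggi \cite{DM} proved that, for the Euclidean norm, every critical set of finite perimeter is a finite union of equal balls. Maggi \cite{Ma2} conjectured the analogous statement for all convex integrands. De Rosa, Kolasi\'nski and Santilli \cite{DKS} proved it for elliptic norms of class $C^{2,\alpha}$, assuming $\H^n(\overline{\pa^*\Om}\setminus\pa^*\Om)=0$. The recent anisotropic Michael--Simon inequalities \cite{FT,DGPR} make this assumption on $\Om$ automatic. Without ellipticity, the closest results concern limits of almost critical points of elliptic approximations of $F$ \cite{DMMN,Sa}. Whether a given critical point, even a Lipschitz one, is such a limit is a question raised in \cite{DMMN}.

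Here we prove Maggi's conjecture for every norm, in every dimension.

\begin{theorem}\label{thm main}
Let $F$ be any norm on $\R^{n+1}$. A set of finite perimeter and finite positive volume is a critical point of the Wulff problem if and only if it is equivalent to a finite union of disjoint Wulff shapes with equal radii, whose boundaries pairwise meet in $\H^n$-negligible sets.
\end{theorem}

\begin{remark}
The last condition matters only if $K$ has facets: two cubes may touch along an edge, but not along a piece of a face. Adding a linear function to $F$ translates $K$ and does not change $P_F$, so the theorem holds whenever $K$ has a center of symmetry.
\end{remark}

As $F$ need not be differentiable, the first variation is a one-sided derivative. Let $\pa F(\nu)=\{z\in K:z\cdot\nu=F(\nu)\}$. For $X\in C^1_c(\R^{n+1};\R^{n+1})$, the area formula shows that $t\mapsto P_F(({\rm Id}+tX)(\Om))$ has at $t=0$ the right derivative
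\begin{equation}\label{first variation}
\de P_F(\Om)[X]=\int_{\pa^*\Om}\max_{z\in\pa F(\nu_\Om)}\Big(F(\nu_\Om)\Div X-\nu_\Om\cdot\nabla X[z]\Big)\,d\H^n\,.
\end{equation}
A set of finite perimeter with $0<|\Om|<\infty$ is a \emph{critical point of the Wulff problem} if
\begin{equation}\label{critical}
\de P_F(\Om)[X]\ge0\qquad\text{whenever}\quad\int_\Om\Div X=0\,.
\end{equation}
In words, no volume-preserving variation by diffeomorphisms lowers the energy at first order. If $F$ is $C^1$ away from the origin, this is the usual definition. The compactness statement of \cite{DM} extends as well, and the integrand may vary along the sequence.

\begin{corollary}\label{cor main}
Let $F_j$ be convex integrands converging pointwise to a norm $F$. Let $\Om_j$, $\Om$ be sets of finite perimeter with $0<|\Om|<\infty$, $|\Om_j\Delta\Om|\to0$ and $P_{F_j}(\Om_j)\to P_F(\Om)$. If, for some $\lambda\in\R$,
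\[
\liminf_{j\to\infty}\de P_{F_j}(\Om_j)[X]\ge\lambda\int_\Om\Div X\qquad\forall X\in C^1_c(\R^{n+1};\R^{n+1})\,,
\]
then $\lambda>0$ and $\Om$ is equivalent to a finite union of disjoint Wulff shapes of radius $n/\lambda$.
\end{corollary}

Much of the argument does not need $F$ to be even. Call a bounded set $\Om$ of finite perimeter and positive volume a \emph{local minimizer} if there is $r_0>0$ such that $P_F(\Om)\le P_F(G)$ whenever $|G|=|\Om|$ and $G\Delta\Om$ lies within distance $r_0$ of $\pa^*\Om$.

\begin{theorem}\label{thm noneven}
Let $F$ be any convex integrand on $\R^{n+1}$.
\begin{enumerate}
\item[(i)] The characterization in Theorem \ref{thm main} holds among bounded open sets with Lipschitz boundary.
\item[(ii)] It holds among all sets of finite perimeter and finite positive volume if $F$ is elliptic of class $C^2$.
\item[(iii)] Every local minimizer is equivalent to a single Wulff shape.
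\end{enumerate}
\end{theorem}

\begin{remark}
For smooth elliptic integrands, (iii) was announced in \cite{DM}. We do not settle the part of Maggi's conjecture in which $F$ is neither elliptic nor even (up to a linear function) and $\Om$ is an arbitrary critical set of finite perimeter. Remark \ref{rmk tetra} shows one obstruction.
\end{remark}

\subsection{The Montiel--Ros argument in divergence form}
After a dilation, a critical point has anisotropic mean curvature $n$ and satisfies $P_F(\Om)=(n+1)|\Om|$. Let $F_*$ be the gauge function of $K$, and let
\begin{equation}\label{def u}
u(y)=\min_{x\notin\Om}F_*(x-y)\,.
\end{equation}
If $\Om$ is smooth and $F$ is elliptic, the computation of Montiel and Ros \cite{MR} says that $u\le1$ and that $\xi=\nabla F(-\nabla u)$ satisfies, in $\Om$,
\begin{equation}\label{calibration}
\xi\in K\,,\qquad\xi\cdot\nabla u=-1\,,\qquad\Div\xi\ge\frac n{1-u}\,.
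\end{equation}
Hence $(1-t)^{-n}P_F(\{u>t\})$ is non-increasing. Integration in $t$ gives the Heintze--Karcher inequality $(n+1)|\Om|\le P_F(\Om)$, in which a critical point is an equality case. Related level set formulations appear in \cite{Br} and \cite[Section 4]{DM}.

The conditions \eqref{calibration} make sense for every $F$, with the divergence taken in the sense of distributions. Chambolle, Morini and Ponsiglione \cite{CMP} use inequalities of this type to define crystalline mean curvature flow. Our task is to derive \eqref{calibration} from \eqref{critical}.

\subsection{Cutting and sliding}
The proofs in \cite{DM,DKS} use a regular part of $\pa\Om$ on which the curvature equation holds pointwise. For a crystal there is no pointwise equation, since the curvature of a facet is a nonlocal quantity. We replace it with a variational inequality. Set $J(G)=P_F(G)-n|G|$, and let $\Om_r$ be the set of points at Euclidean distance more than $r$ from the complement of $\Om$. We prove that
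\begin{equation}\label{outward}
J(\Om_r)\le J(G)\qquad\text{whenever $r>0$ and $\Om_r\subset G\cc\Om$}\,.
\end{equation}

We first average the equilibrium equation over balls of radius $h$. An explicit vector field on a spherical shell (step one) turns the result into a way of cutting from $G$ a layer of thickness comparable to $h$ along $\pa\Om$, while increasing $J$ by at most $o(h)$ (step two). The error is $o(h)$, and not just $O(h)$, because $\Om$ blows up to a half-space at almost every boundary point. We then slide $\Om$ across $G$ and cut again after each displacement of order $h$. After $O(1/h)$ cuts the total error still vanishes, and \eqref{outward} follows (step three).

Unlike criticality, \eqref{outward} behaves well when $F$ is perturbed. An obstacle problem gives approximations of $\Om$ that are mean convex for elliptic approximations of $F$ (step four), and these yield \eqref{calibration} (step five). We use neither Allard's regularity theorem nor a strong maximum principle. The one deep input is a lower density bound, which we obtain from \cite{DGPR}.

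\subsection{Organization of the paper}
Section \ref{sec background} collects the tools and the first properties of critical points. Theorem \ref{thm main} and Corollary \ref{cor main} are proved in section \ref{sec main}, and Theorem \ref{thm noneven} in section \ref{sec noneven}.

\section{Background material}\label{sec background}

\subsection{Convex integrands}
We say that $F$ is \emph{elliptic} if it is $C^2$ away from the origin and $\nabla^2F(\nu)$ is positive definite on $\nu^\perp$. Then $K$ is strictly convex, $\nabla F$ is injective on the unit sphere, $F_*$ is $C^2$ away from the origin, and
\begin{equation}\label{duality}
F(\nabla F_*(x))=1\,,\qquad\nabla F(\nabla F_*(x))=x/F_*(x)\,.
\end{equation}
Every convex integrand is a locally uniform limit of elliptic ones; see \cite{Sn}.

Let $F$ be elliptic. For $g\in C^2$ with $\nabla g\ne0$, set
\[
H_g=\Div\big(\nabla F(\nabla g)\big)=\tr\big(\nabla^2F(\nabla g)\nabla^2g\big)\,.
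\]
This is the anisotropic mean curvature of the sublevel sets of $g$. By \eqref{duality}, $H_{F_*}=n/F_*$. An open set $U$ is \emph{$\lambda$-mean convex for $F$} if $H_g(x)\ge\lambda$ whenever $x\in\pa U$, $g$ is $C^2$ near $x$, $g(x)=0$, $\nabla g(x)\ne0$, and $g\ge0$ outside $U$ near $x$.

For elliptic $F$ and $\nu,p\ne0$ we also set, with $z=\nabla F(\nu)$, $b_\pm=\nabla F(\pm p)$ and $v=b_+-b_-$,
\begin{equation}\label{excess}
\begin{split}
\mathcal E(\nu,p)&=[\nu\cdot(z-b_-)]\,(p\cdot v)-(\nu\cdot v)\,[p\cdot(z-b_-)]\\
&=[\nu\cdot(z-b_-)]\,[p\cdot(b_+-z)]+[\nu\cdot(z-b_+)]\,[p\cdot(z-b_-)]\,.
\end{split}
\end{equation}
The four brackets in the last line are non-negative, and they are positive unless $\nu$ is parallel to $p$.

\subsection{Sets of finite perimeter}
We refer to \cite{AFP,Ma1}. We write $\nu=\nu_\Om$ and $\mu=F(\nu)\,\H^n\llcorner\pa^*\Om$. The constants $c,C>0$ may depend on $F$ and $\Om$. If $x\in\pa^*\Om$, then $(\Om-x)/h$ converges locally in measure to $\{y:y\cdot\nu(x)<0\}$ as $h\to0^+$. The corresponding rescalings of $\mu$ and of $\nu\,\H^n\llcorner\pa^*\Om$ converge weakly-$*$ to the analogous measures of that half-space.

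For smooth vector fields, $\Div(b\,\Div X-\nabla X[b])$ is symmetric in $b$ and $X$. By the divergence theorem and approximation, for $b\in C^1$ and $X\in C^1_c$ we have
\begin{equation}\label{null}
\int_{\pa^*\Om}(b\cdot\nu)\Div X-\nu\cdot\nabla X[b]\,d\H^n=\int_{\pa^*\Om}(X\cdot\nu)\Div b-\nu\cdot\nabla b[X]\,d\H^n\,.
\end{equation}

Suppose that $\Om$ has finite perimeter and finite positive volume, and that
\begin{equation}\label{density}
\mu(B_r(x))\ge c\,r^n\qquad\forall x\in\spt\mu\,,\ r\in(0,1)\,.
\end{equation}
Then, as in \cite[Section 2.4]{DM}, $\Om$ is equivalent to a bounded open set with $\pa\Om=\spt\mu$ and $\H^n(\pa\Om\setminus\pa^*\Om)=0$. We call $\Om$ \emph{normalized} if \eqref{density} holds, $\Om$ is this representative, and $P_F(\Om)=(n+1)|\Om|$.

\begin{theorem}[Schmidt \cite{Sm}]\label{thm schmidt}
If $\Om$ is a bounded open set with $\H^n(\pa\Om)=P(\Om)<\infty$, there are smooth sets $G_k\cc\Om$ with $|\Om\setminus G_k|\to0$ and $P(G_k)\to P(\Om)$.
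\end{theorem}

Here $P$ is the Euclidean perimeter. By Reshetnyak's continuity theorem, $P_F(G_k)\to P_F(\Om)$ as well.

\subsection{Measures with controlled divergence}
The following estimate of De Philippis, Gennaioli, Pigati and Rindler replaces the monotonicity formula.

\begin{theorem}[{\cite[Theorem 1.1]{DGPR}}]\label{thm dgpr}
Let $\mathcal K\subset\R^{D\times(n+1)}$, $D\ge n+1$, be a compact convex set of matrices of rank at least $n$. Let $M\subset\R^{n+1}$ be a Borel set with $\H^n(M)<\infty$, let $\sigma=\theta\,\H^n\llcorner M$ be a finite positive measure, and let $A:M\to\mathcal K$ be Borel. If the row-wise divergence of $A\sigma$ is a finite measure, then
\[
\sigma(\R^{n+1})\le C(n,\mathcal K)\,\H^n(M)^{1/n}\,|\Div(A\sigma)|(\R^{n+1})\,.
\]
\end{theorem}

\subsection{First properties of critical points}

\begin{lemma}\label{lemma multiplier}
Let $F$ be a convex integrand. A set $\Om$ of finite perimeter and finite positive volume is critical if and only if there are $\lambda\in\R$ and a Borel field $z$ on $\pa^*\Om$, with $z\in\pa F(\nu)$ a.e., such that for all $X\in C^1_c$
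\begin{equation}\label{EL}
\int_{\pa^*\Om}F(\nu)\Div X-\nu\cdot\nabla X[z]\,d\H^n=\lambda\int_\Om\Div X\,.
\end{equation}
The unions of Wulff shapes described in Theorem \ref{thm main} are critical.
\end{lemma}

\begin{proof}
Clearly \eqref{EL} implies \eqref{critical}. For the converse, let $\eta=\nu/F(\nu)$ and consider on $L^1(\mu;\R^{n+1})$ the bounded sublinear functional $\mathcal S(\zeta)=\int\max_{z\in\pa F(\eta)}z\cdot\zeta\,d\mu$. Then $\de P_F(\Om)[X]=\mathcal S(\zeta_X)$, where $\zeta_X=(\Div X)\eta-(\nabla X)^T\eta$. By the Hahn--Banach theorem there is a linear functional $\ell\le\mathcal S$ with $\ell(\zeta_X)=0$ whenever $\int_\Om\Div X=0$. Thus $\ell(\zeta_X)=\lambda\int_\Om\Div X$ for some $\lambda$. Write $\ell(\zeta)=\int z\cdot\zeta\,d\mu$ with $z\in L^\infty$. Testing $\ell\le\mathcal S$ with constant vectors times characteristic functions gives $z\in\pa F(\nu)$ a.e.

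For $c+rK$, identity \eqref{null} with $b=(x-c)/r$ is \eqref{EL} with $z=b$ and $\lambda=n/r$. These identities add up when the boundaries overlap in negligible sets.
\end{proof}

For the sake of Corollary \ref{cor main} we relax \eqref{EL} slightly. Let $\Gamma=\{(z,\eta):F(\eta)=1,\ z\in\pa F(\eta)\}$, a compact set. A \emph{stress for $\Om$ with multiplier $\lambda$} is a measure $dV=d\pi_x(z,\eta)\,d\mu(x)$, where the $\pi_x$ are probability measures on $\Gamma$ with $\int\eta\,d\pi_x=\nu(x)/F(\nu(x))$, such that
\begin{equation}\label{stress}
\int\Div X-\eta\cdot\nabla X[z]\,dV=\lambda\int_\Om\Div X\qquad\forall X\in C^1_c\,.
\end{equation}
By Lemma \ref{lemma multiplier}, a critical point has a stress in which each $\pi_x$ is a Dirac mass.

\begin{lemma}\label{lemma prep}
Let $\Om$ have finite perimeter, finite positive volume, and a stress with multiplier $\lambda$. Then $nP_F(\Om)=\lambda(n+1)|\Om|$, so that $\lambda=n$ after a dilation. If moreover $F$ is even or elliptic, the dilated set is equivalent to a normalized one.
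\end{lemma}

\begin{proof}
For the first assertion, test \eqref{stress} with $\chi(x/R)\,x$, where $\chi$ is a cut-off function, and let $R\to\infty$. It remains to prove \eqref{density}. For a probability measure $\pi$ on $\Gamma$, define a matrix $A_\pi$ by
\[
A_\pi p=\Big(p-\int(z\cdot p)\,\eta\,d\pi\,,\ \bar\eta\wedge p\Big)\,,\qquad\bar\eta=\int\eta\,d\pi\,.
\]
These matrices form a compact convex set. We claim that $\dim\ker A_\pi\le1$. This is clear if $\bar\eta\ne0$. Let $\bar\eta=0$, fix $(z_0,\eta_0)\in\spt\pi$, and take $p\in\ker A_\pi\setminus\{0\}$.

If $F$ is even, then $F(p)\le\int|z\cdot p|\,d\pi$, while $|z\cdot p|\le F(p)$ on $K$. So $|z_0\cdot p|=F(p)>0$, and the kernel meets $z_0^\perp$ only at the origin. If $F$ is elliptic, the first line of \eqref{excess} gives $\int\mathcal E(\eta,p)\,d\pi=0$, so $p$ is parallel to $\eta_0$. The claim follows in both cases.

Let $A(x)=A_{\pi_x}$. By \eqref{stress}, and because $\nu\,\H^n\llcorner\pa^*\Om=-D1_\Om$ is curl-free, $|\Div(A\mu)|\le C\mu$. Fix $x\in\spt\mu$ and set $f(r)=\mu(B_r(x))>0$. Apply Theorem \ref{thm dgpr} to $\sigma=\chi\mu$, with radial cut-off functions $\chi$ converging to $1_{B_r(x)}$. We get $f\le Cf^{1/n}(f'+f)$ for a.e.\ $r$. The increasing function $(e^rf(r))^{1/n}$ thus has derivative at least $c$ a.e., and \eqref{density} follows.
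\end{proof}

\section{Critical points of the Wulff problem}\label{sec main}

\begin{proof}[Proof of Theorem \ref{thm main}]
By Lemmas \ref{lemma multiplier} and \ref{lemma prep}, it suffices to show that a normalized set $\Om$ having a stress $V$ with multiplier $n$ is a union of Wulff shapes of radius $1$ as in the statement. The stress and the evenness of $F$ are used only in steps one and two. For $h\in(0,1)$ we set
\[
w(p)=\tfrac12\big(h^2-|p|^2\big)_+\,.
\]

\medskip
\noindent\emph{Step one}: We show that there is $\tau\in(0,1/4)$, depending only on $K$, with the following property. For each $z\in K$ there is a Lipschitz field $\Theta_z$ on $\R^{n+1}$ with $\Theta_z(p)\in w(p)K$ and
\begin{equation}\label{shell}
-\Div\Theta_z(p)\ge|z\cdot p|\qquad\text{for a.e. $p$ with $(1-2\tau)h<|p|<h$}\,.
\end{equation}
Let $\overline{B_{r_K}}\subset K\subset B_{R_K}$, and set
\[
\kappa=\frac{r_K}{4R_K^2}\,,\qquad\tau=\min\Big\{\frac1{8(n+3)},\frac{\kappa\,r_K}4\Big\}\,.
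\]
Let $t(p)$ be the truncation of $\kappa h\,z\cdot p$ to the interval $[-w(p),w(p)]$, and define
\[
\Theta_z=t\,z+(w-|t|)\,r_K\,\frac ph\,.
\]
For $|p|\le h$ the points $\pm z$ and $r_Kp/h$ belong to $K$, so $\Theta_z\in wK$. The field is continuous in $(z,p)$, and Lipschitz in $p$ uniformly in $z$.

Where $\kappa h|z\cdot p|>w>0$ we have $\Theta_z={\rm sign}(z\cdot p)\,w\,z$, and \eqref{shell} is an equality. Where $\kappa h|z\cdot p|<w$ we use $|p|^2=h^2-2w$, and the bound $w\le2\tau h^2$ in the shell, to get
\begin{align*}
-\Div\Theta_z&=-\kappa h|z|^2+\frac{r_K}h\Big(|p|^2+|t|-(n+1)(w-|t|)\Big)\\
&\ge-\frac{r_Kh}4+\frac{r_K}h\big(h^2-(n+3)w\big)\ge\frac{r_Kh}2\ge\frac{2\tau h}\kappa\ge|z\cdot p|\,.
\end{align*}
The remaining points of the shell form a null set.

\medskip
\noindent\emph{Step two}: We prove the following \emph{cut-off property}. For every $\de>0$ and every sufficiently small $h$, there are Lipschitz maps $\psi:\R^{n+1}\to[0,1]$ and $Y:\R^{n+1}\to\R^{n+1}$, and a function $E\ge0$, such that
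\begin{equation}\label{cutoff}
\begin{gathered}
\psi=0\ \text{on }\Om_h\,,\qquad\psi=1\ \text{on }\Om\setminus\Om_{(1-\tau)h}\,,\qquad Y\in\psi K\,,\qquad\int_\Om E\le\de h\,,\\
\Div Y\ge F(\nabla\psi)+n\psi-E\qquad\text{a.e. in }\Om_{(1-2\tau)h}\,.
\end{gathered}
\end{equation}
Writing $p=x-y$ and integrating in $x$, we set
\begin{align*}
m(y)&=\int w(p)\,d\mu\,,& q(y)&=\int_{B_h(y)}p\,d\mu\,,\\
\omega(y)&=\int_{\pa^*\Om}w(p)\,\nu\,d\H^n\,,& W(y)&=\int\Theta_z(p)\,dV\,.
\end{align*}
Then $m$ and $W$ are Lipschitz, $\nabla m=q$ a.e., $W\in mK$ and $F(\omega)\le m$.

For a.e.\ $y$ we have $\mu(\pa B_h(y))=0$, and by approximation we can then test \eqref{stress} with $X=w(\cdot-y)\,v$ for any $v\in K$. Since $F$ is even, $|\eta\cdot v|\le1$, and so
\[
(q+n\omega)\cdot v=\int_{\{|p|<h\}}(\eta\cdot v)(z\cdot p)\,dV\le\int_{\{|p|<h\}}|z\cdot p|\,dV\,.
\]
If $y\in\Om_{(1-2\tau)h}$, then $|p|>(1-2\tau)h$ for all $x\in\pa\Om$. By \eqref{shell} and Fubini's theorem, the last integral is at most $\Div W(y)$ for a.e.\ such $y$. Maximizing over $v$, we find that a.e.\ in $\Om_{(1-2\tau)h}$
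\begin{equation}\label{key}
\Div W\ge F(q+n\omega)=F(\nabla m)+n\,m-\mathcal D\,,
\end{equation}
where $\mathcal D=F(q)+nm-F(q+n\omega)$.

We claim that $\int_\Om\mathcal D=o(h^{n+3})$. For any $v\in\pa F(q)$ we have
\[
0\le\mathcal D\le n(m-v\cdot\omega)\le2nm\,.
\]
By Fubini's theorem,
\begin{equation}\label{fubini}
\frac1{h^{n+3}}\int_\Om\mathcal D=\int d\mu(x)\int_{B_1\cap(\Om-x)/h}\frac{1-|y|^2}2\,\frac{\mathcal D}m(x+hy)\,dy\,.
\end{equation}
Fix $x\in\pa^*\Om$. The part of $B_1\cap(\Om-x)/h$ where $y\cdot\nu(x)\ge0$ has vanishing measure as $h\to0^+$. If $y\in B_1$ and $y\cdot\nu(x)<0$, then blowing up at $x$ shows that, at the point $x+hy$,
\[
\frac q{h^{n+1}}\to F(\nu(x))\int_{\nu(x)^\perp\cap B_1(y)}(x'-y)\,d\H^n_{x'}\,,\qquad\frac\omega m\to\frac{\nu(x)}{F(\nu(x))}\,.
\]
The first limit is a positive multiple of $\nu(x)$. Since $v\cdot q=F(q)$, we get $v\cdot\nu(x)\to F(\nu(x))$. Hence $v\cdot\omega/m\to1$ and $\mathcal D/m\to0$. The claim follows by dominated convergence.

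If $y\in\Om\setminus\Om_{(1-\tau)h}$, then $w(\cdot-y)\ge\tau h^2/4$ on a ball of radius $\tau h/2$ centered on $\pa\Om$. By \eqref{density}, $m(y)\ge m_h:=c\,h^{n+2}$. We set
\[
\psi=\frac m{\max\{m,m_h\}}\,,\qquad Y=\frac W{\max\{m,m_h\}}\,,\qquad E=\frac{\mathcal D}{m_h}\,.
\]
On $\{m\le m_h\}$ the inequality in \eqref{cutoff} is \eqref{key} divided by $m_h$. On $\{m>m_h\}$ we have $\psi=1$, and \eqref{key} together with $W\cdot\nabla m\le mF(\nabla m)$ gives $\Div Y\ge n-\mathcal D/m$. This proves \eqref{cutoff}.

\medskip
\noindent\emph{Step three}: We deduce \eqref{outward} from the cut-off property. Extend $J$ to compactly supported $BV$ functions by $J(f)=\int F(-Df)-n\int f$. Suppose that $0\le f\le1$ and that $f$ has compact support in $\Om_{(1-2\tau)h}$. By \eqref{cutoff},
\[
\int f\,\big(F(\nabla\psi)+n\psi-E\big)\le\int f\Div Y\le\int\psi\,F(-Df)\,.
\]
Since $F(-D((1-\psi)f))\le(1-\psi)F(-Df)+fF(\nabla\psi)$, it follows that
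\begin{equation}\label{one cut}
J\big((1-\psi)f\big)\le J(f)+\de h\,.
\end{equation}
Moreover $(1-\psi)f$ vanishes outside $\Om_{(1-\tau)h}$. It therefore has compact support in $a+\Om_{(1-2\tau)h}$ whenever $|a|<\tau h$, and we can cut it again with $\psi(\cdot-a)$.

Fix $r>0$, and let $\mathcal A$ be the class of $BV$ functions $f$ with compact support in $\Om$ and $1_{\Om_r}\le f\le1$. We claim that for every $f\in\mathcal A$ and $b\in B_r$ there is $f'$ with
\begin{equation}\label{slide}
f'\in\mathcal A\,,\qquad f'\le f\,1_{b+\Om}\,,\qquad J(f')\le J(f)\,.
\end{equation}
Given $\de$, take $h<r-|b|$ so small that \eqref{cutoff} holds and $\spt f\subset\Om_h$. Let $N=\lfloor|b|/(\tau h)\rfloor+1$ and
\[
f_h=f\prod_{k=0}^N\big(1-\psi(\cdot-kb/N)\big)\,.
\]
Then $1_{\Om_r}\le f_h\le f\,1_{b+\Om}$, and $N+1$ applications of \eqref{one cut} give
\[
J(f_h)\le J(f)+\de\,\big(|b|/\tau+2h\big)\,.
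\]
Letting $\de\to0^+$ and $h\to0^+$, we obtain \eqref{slide} by compactness in $BV$ and lower semicontinuity.

Now start from $f=1_G$ and apply \eqref{slide} successively along a dense sequence $\{b_i\}\subset B_r$. The functions decrease to some $f_\infty\ge1_{\Om_r}$ with $J(f_\infty)\le J(G)$, which vanishes a.e.\ outside $\bigcap_i(b_i+\Om)$. If $y$ belongs to this intersection, then $B_r(y)\subset\overline\Om$. As $|\pa\Om|=0$ and $\pa\Om=\spt\mu$, this forces $B_r(y)\subset\Om$. The points at distance exactly $r$ from $\pa\Om$ form a null set. Hence $f_\infty=1_{\Om_r}$, and \eqref{outward} is proved. In particular $\Om_r$ has finite perimeter.

\medskip
\noindent\emph{Step four}: We deduce from \eqref{outward} that there are elliptic integrands $F_j\to F$, numbers $r_j\to0^+$ and $\lambda_j\to n$, and open sets $U_j$ such that
\begin{equation}\label{approx}
\Om_{r_j}\subset U_j\subset\Om\,,\qquad\text{$U_j$ is $\lambda_j$-mean convex for $F_j$}\,.
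\end{equation}
By a diagonal argument we may work with fixed $r>0$ and $\lambda\in(0,n)$. Take elliptic $F_j\to F$, and let $G_j$ minimize $P_{F_j}(G)-\lambda|G|$ among the sets with $\Om_r\subset G\subset\Om_{r/2}$. By minimality and by \eqref{outward},
\[
P_{F_j}(G_j)\le P_{F_j}(\Om_r)+\lambda|G_j\setminus\Om_r|\,,\qquad P_F(G_j)\ge P_F(\Om_r)+n|G_j\setminus\Om_r|\,.
\]
The perimeters of the $G_j$ are bounded and $F_j\to F$ uniformly on the sphere. Therefore $|G_j\setminus\Om_r|\to0$.

Let $x\notin\Om_{3r/4}$ and $\alpha(s)=|G_j\cap B_s(x)|$ for $s\le r/4$. Comparison with $G_j\setminus B_s(x)$ and the isoperimetric inequality give $c\,\alpha^{n/(n+1)}\le C\alpha'+\lambda\alpha$ a.e. For large $j$ the last term can be absorbed, since $\alpha\le|G_j\setminus\Om_r|$. If $\alpha(r/8)>0$ we then get $\alpha(r/4)\ge c\,r^{n+1}$, which is impossible for large $j$, uniformly in $x$. So $G_j\subset\Om_{3r/4}$ up to a null set.

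Let $U$ be the open set of points having a neighborhood contained in $G_j$ up to a null set. Then $\Om_r\subset U\cc\Om_{r/2}$. If $U$ is not $\lambda$-mean convex for $F_j$, there is a test function $g$ at some $x\in\pa U$ with $H_g(x)<\lambda$. Adding a small multiple of $|\cdot-x|^2$ to $g$, we find a ball $B\cc\Om_{r/2}$ centered at $x$ such that $H_g<\lambda$ in $B$ and $g\ge c|\cdot-x|^2$ on $B\setminus U$. For small $\e>0$ the set $T=(B\cap\{g<\e\})\setminus G_j$ is, up to a null set, compactly contained in $B$. Also $|T|>0$, because $x\notin U$. The field $\zeta=\nabla F_j(\nabla g)$ satisfies $\zeta\cdot\nu'\le F_j(\nu')$ for all $\nu'$, with equality for the outer normal of $\{g<\e\}$. By the divergence theorem,
\[
P_{F_j}(G_j\cup T)-P_{F_j}(G_j)\le\int_T\Div\zeta<\lambda|T|\,,
\]
against the minimality of $G_j$.

\medskip
\noindent\emph{Step five}: We deduce from \eqref{approx} that the function $u$ in \eqref{def u} satisfies $u\le1$, and that \eqref{calibration} holds for some Borel field $\xi$.

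Let $u_j(y)=\min_{x\notin U_j}(F_j)_*(x-y)$. This function is locally semiconcave in $U_j$, and so it has a second order Taylor expansion at a.e.\ $y\in U_j$. Fix such a point, let $t=u_j(y)$, and choose $x\in\pa U_j$ with $(F_j)_*(x-y)=t$. Then $-\nabla u_j(y)=\nabla(F_j)_*(x-y)$. By \eqref{duality}, the field $\xi_j=\nabla F_j(-\nabla u_j)$ satisfies
\[
F_j(-\nabla u_j)=1\,,\qquad\xi_j=(x-y)/t\,,\qquad\xi_j\cdot\nabla u_j=-1\qquad\text{at }y\,.
\]
Let $\phi$ be the second order Taylor polynomial of $u_j$ at $y$ minus $\e|\cdot-y|^2$. For $s\in\R$, define near $x$
\[
g(x')=(F_j)_*(x'-y')-\phi(y')\,,\qquad\text{where }y'=y+s(x'-x)\,.
\]
Since $\phi\le u_j$ near $y$, we have $g\ge0$ outside $U_j$. Moreover $g(x)=0$, $\nabla g(x)=-\nabla u_j(y)$, and
\[
\nabla^2g(x)=(1-s)^2\nabla^2(F_j)_*(x-y)-s^2\nabla^2\phi(y)\,.
\]
We use \eqref{approx} and let $\e\to0^+$ to obtain
\[
\lambda_j\le(1-s)^2\,\frac nt+s^2H_j(y)\,,\qquad H_j:=-\tr\big(\nabla^2F_j(-\nabla u_j)\nabla^2u_j\big)\,.
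\]
The choice $s=0$ gives $u_j\le n/\lambda_j$. This inequality is strict a.e., because $\nabla u_j\ne0$ a.e.\ in $U_j$. The choice $s=1-\lambda_jt/n$ then gives $H_j\ge\lambda_j/(1-\lambda_ju_j/n)$ a.e.

To pass to distributions, let $\Phi=\nabla(F_j^2/2)$, whose gradient is bounded, symmetric and non-negative. Let $u_j^\e$ be the mollifications of $u_j$. By semiconcavity, the functions $\Div\Phi(-\nabla u_j^\e)$ are locally bounded from below, uniformly in $\e$. They converge a.e.\ to $H_j-\xi_j\cdot\nabla^2u_j[\xi_j]$, and the last term vanishes because $u_j$ is affine on the segment $[y,x]$. Since $\Phi(-\nabla u_j)=\xi_j$, Fatou's lemma gives
\[
\Div\xi_j\ge\frac{\lambda_j}{1-\lambda_ju_j/n}\qquad\text{as distributions in }U_j\,.
\]

Now $u_j\to u$ uniformly, so $u\le1$. Extend $\xi_j$ by zero and pass to a subsequence converging weakly-$*$ in $L^\infty(\Om)$ to some $\xi$. Then $\xi\in K$ a.e., and $\Div\xi\ge n/(1-u)$ by Fatou's lemma. The non-negative measures $\Div\xi_j$ are locally bounded in $\Om$. Integration by parts therefore shows that $\xi_j\cdot\nabla(u_j-u)\to0$ as distributions. Hence $\xi\cdot\nabla u=-1$ a.e.\ in $\Om$.

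\medskip
\noindent\emph{Conclusion of the proof}: By \eqref{calibration}, $\sigma=\Div((1-u)^{-n}\xi)$ is a non-negative measure in $\{0<u<1\}$. For a Lipschitz function $g$, set
\[
Q_g(t)=\frac1{(1-t)^n}\int_{\{u=t\}}\frac g{|\nabla u|}\,d\H^n\,.
\]
For $\phi\in C^1_c((0,1))$, the coarea formula and $\xi\cdot\nabla u=-1$ give
\begin{equation}\label{mono}
\int_0^1\phi'\,Q_g\,dt=\int\phi(u)\,g\,d\sigma+\int\phi(u)\,\frac{\xi\cdot\nabla g}{(1-u)^n}\,.
\end{equation}
Taking $g=1$, we see that $Q_1$ agrees a.e.\ with a non-increasing function.

Let $G_k$ be as in Theorem \ref{thm schmidt}. Test $\Div\xi\ge0$ with $(1-u/t)_+$ times a mollification of $1_{G_k}$. Since $\xi\in K$, we find $|G_k\cap\{u<t\}|\le t\,P_F(G_k)$, and thus $|\{0<u<t\}|\le t\,P_F(\Om)$. Letting $t\to0^+$ and using monotonicity, we get $Q_1\le P_F(\Om)$ a.e. Therefore
\[
|\Om|=\int_0^1(1-t)^nQ_1(t)\,dt\le\frac{P_F(\Om)}{n+1}=|\Om|\,.
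\]
It follows that $Q_1=P_F(\Om)$ a.e., that $\sigma=0$, and that
\begin{equation}\label{volumes}
|\{u>t\}|=(1-t)^{n+1}|\Om|\qquad\forall t\in[0,1)\,.
\end{equation}

In particular the compact set $Z=\{u=1\}$ is not empty. Let
\[
d(y)=\min_{c\in Z}F_*(y-c)\,,\qquad g=u+d-1\,.
\]
By the triangle inequality for $F_*$, we have $g\ge0$ on $\R^{n+1}$ and $\xi\cdot\nabla d\le1$, that is, $\xi\cdot\nabla g\le0$. By \eqref{mono}, $Q_g$ agrees a.e.\ with a non-decreasing function. But $g=0$ on $Z$, and so
\[
0\le Q_g(t)\le P_F(\Om)\max_{\{u\ge t\}}g\to0\qquad\text{as }t\to1^-\,.
\]
Hence $g=0$ in $\Om$. Together with $g\ge0$, this gives
\[
\{u>t\}=\{d<1-t\}=Z+(1-t)\,{\rm int}\,K\qquad\forall t\in[0,1)\,.
\]
If $Z$ contains $N$ distinct points, then \eqref{volumes} with $t$ close to $1$ gives $N|K|\le|\Om|$. So $Z$ is finite, and the same formula gives $|\Om|=\#Z\,|K|$. Thus $\Om$ is the union of the Wulff shapes $c+{\rm int}\,K$, $c\in Z$, and these are disjoint.

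Finally, $P_F(\Om)=(n+1)|\Om|=\#Z\,P_F(K)$. At $\H^n$-a.e.\ point common to two of the boundaries, $\Om$ has density one, so these points do not contribute to $P_F(\Om)$. They must therefore form an $\H^n$-negligible set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor main}]
The $F_j$ converge locally uniformly. By lower semicontinuity on open sets and convergence of the total masses, the measures $\mu_j=F_j(\nu_{\Om_j})\H^n\llcorner\pa^*\Om_j$ converge narrowly to $\mu$. Push $\mu_j$ forward by $x\mapsto(x,\nu_{\Om_j}/F_j(\nu_{\Om_j}))$. A subsequence converges to a measure $V_0$ on $\{(x,\eta):F(\eta)=1\}$ with first marginal $\mu$. Since $D1_{\Om_j}$ converges weakly-$*$ to $D1_\Om$, the mean of $\eta$ given $x$ is $\nu/F(\nu)$.

With $\zeta_X$ as in Lemma \ref{lemma multiplier}, bound $\max_{z\in\pa F_j(\eta)}z\cdot\zeta_X$ from above by $(F_j(\eta+t\zeta_X)-F_j(\eta))/t$. Letting $j\to\infty$ and then $t\to0^+$, we find
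\[
\lambda\int_\Om\Div X\le\int\max_{z\in\pa F(\eta)}z\cdot\zeta_X\,dV_0\qquad\forall X\in C^1_c\,.
\]
The Hahn--Banach argument, now in $L^1(V_0)$, gives $z(x,\eta)\in\pa F(\eta)$ with $\int z\cdot\zeta_X\,dV_0=\lambda\int_\Om\Div X$. So $\Om$ has a stress with multiplier $\lambda$, and Lemma \ref{lemma prep} and the proof above apply.
\end{proof}

\section{Integrands without symmetry}\label{sec noneven}

By section \ref{sec main}, for any convex integrand a normalized set has the form stated in Theorem \ref{thm main} as soon as it satisfies the cut-off property, or \eqref{outward}, or \eqref{approx}. We check one of these in each case.

\begin{proof}[Proof of Theorem \ref{thm noneven}]
In (i) and (ii), Lemma \ref{lemma multiplier} gives the ``if'' part. For the converse we may assume that $\Om$ is normalized and satisfies \eqref{EL} with $\lambda=n$. This follows from Lemmas \ref{lemma multiplier} and \ref{lemma prep}, since \eqref{density} is automatic for a Lipschitz domain. Subtracting \eqref{null} from \eqref{EL}, we get
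\begin{multline}\label{shifted}
\int_{\pa^*\Om}\nu\cdot(z-b)\,\Div X-\nu\cdot\nabla X[z-b]\,d\H^n\\
=\int_{\pa^*\Om}(n-\Div b)\,X\cdot\nu+\nu\cdot\nabla b[X]\,d\H^n\,.
\end{multline}

\medskip
\noindent\emph{Lipschitz domains}: We prove the cut-off property. Cover $\pa\Om$ with finitely many charts in which $\Om$ is a subgraph in a unit direction $e_k$. Let $\chi_k$ be a subordinate smooth partition of unity, and set $a=\sum_k\chi_ke_k$. There is $\gamma\in(0,1)$ such that, for $x\in\pa\Om\cap\spt\chi_k$, we have $x+s(e_k+v)\notin\Om$ whenever $|v|\le\gamma$ and $0<s<\gamma$. In particular $a\cdot\nu\ge\gamma$ on $\pa^*\Om$.

Set $\tau=\gamma^2/64$. Let $y\in\Om_{(1-2\tau)h}$, $x\in\pa\Om\cap\spt\chi_k\cap B_h(y)$ and $p=x-y$. Then $e_k\cdot p\ge\gamma h/8$. Otherwise the point $x'=x+(\gamma h/8)(e_k-\gamma p/h)\notin\Om$ would satisfy
\[
|x'-y|^2\le h^2\Big(1-\frac{\gamma^2}8+\frac{3\gamma^2}{64}\Big)<(1-2\tau)^2h^2\,.
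\]
Hence, for small $h$, $a(x)\cdot p\ge w(p)\,|\Div a(x)|$ for all $x\in\pa\Om\cap B_h(y)$.

Let $\tilde\mu=(a\cdot\nu)\,\H^n\llcorner\pa^*\Om$, and now set
\[
m(y)=\int w(p)\,d\tilde\mu\,,\qquad W(y)=\int w(p)\,z\,d\tilde\mu\,,\qquad\mathcal D(y)=\int w(p)\,|z-\zeta(y)|\,d\tilde\mu\,,
\]
where $\zeta=W/m\in K$ on $\{m>0\}$ and $\zeta=0$ elsewhere. Apply \eqref{shifted} with $X=w(\cdot-y)\,a$ and a constant $b\in K$. For a.e.\ $y\in\Om_{(1-2\tau)h}$ we get
\begin{align*}
\Div W-b\cdot\nabla m-n\,m&=\int_{\pa^*\Om\cap B_h(y)}\nu\cdot(z-b)\,(a\cdot p-w\Div a)+w\,\nu\cdot\nabla a[z-b]\,d\H^n\\
&\ge-C\int w\,|z-b|\,d\tilde\mu\,.
\end{align*}
Take $b=(1-\theta)\zeta(y)+\theta v$, with $v\in\pa F(\nabla m(y))$ and $\theta\in[0,1]$. Where $m>0$ this gives
\begin{equation}\label{lip key}
m\Div\zeta\ge\theta\big(F(\nabla m)-\zeta\cdot\nabla m\big)+n\,m-C(\mathcal D+\theta m)\,.
\end{equation}
As in step two, $m\ge m_h=c\,h^{n+2}$ on $\Om\setminus\Om_{(1-\tau)h}$. For $L\ge2$ let
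\[
\beta(t)=\min\Big\{1,\frac{\log(1+Lt/m_h)}{\log(1+L)}\Big\}\,,\qquad\psi=\beta(m)\,,\qquad Y=\psi\,\zeta=\frac{\beta(m)}m\,W\,.
\]
These maps are Lipschitz. By concavity, $\theta=m\beta'(m)/\beta(m)$ belongs to $[0,1]$. With this choice, \eqref{lip key} yields the inequality in \eqref{cutoff} with
\[
E=C\Big(\frac{L\,\mathcal D}{m_h}+\frac{1_{\{m>0\}}}{\log(1+L)}\Big)\,.
\]
Since $|\Om\setminus\Om_h|\le Ch$, the second term has integral at most $\de h/2$ over $\Om$ if $L$ is large. If $x\in\pa^*\Om$ is a Lebesgue point of $z$, then $\zeta(x+hy)\to z(x)$ for every $y\in B_1$. Fubini's theorem and dominated convergence give $\int_\Om\mathcal D=o(h^{n+3})$, as in \eqref{fubini}. This proves \eqref{cutoff}.

\medskip
\noindent\emph{Elliptic integrands}: We show that $\Om$ is $n$-mean convex, so that \eqref{approx} holds with $F_j=F$ and $U_j=\Om$. We combine a weak maximum principle in the spirit of \cite{DDH} with an Alexandrov--Bakelman--Pucci argument; compare \cite{Sch,DKS,KS} for even integrands.

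Let $g$ be $C^2$ with $\nabla g\ne0$ near a closed ball $B$ centered at $x_0\in\pa\Om$. Suppose that $g(x_0)=0$ and $g>0$ on $(B\cap\pa\Om)\setminus\{x_0\}$. Set
\[
e=\frac{\nabla g}{|\nabla g|}\,,\qquad b_\pm=\nabla F(\pm\nabla g)\,,\qquad v=b_+-b_-\,,\qquad\check H_g=\tr\big(\nabla^2F(-\nabla g)\nabla^2g\big)\,.
\]
For small $\e$, and after a cut-off that does not affect $B\cap\pa\Om$, we may use $b=b_-$ and $X=(\e-g)_+^2\,v$ in \eqref{shifted}. With $z=\nabla F(\nu)$ and $\mathcal E$ as in \eqref{excess}, the result is
\[
2\int_{B\cap\pa^*\Om}(\e-g)_+\,\mathcal E(\nu,\nabla g)\,d\H^n=\int_{B\cap\pa^*\Om}(\e-g)_+^2\,\mathcal R(x,\nu)\,d\H^n\,,
\]
where
\[
\mathcal R=\nu\cdot(z-b_-)\Div v-\nu\cdot\nabla v[z-b_-]-\nu\cdot\nabla b_-[v]+(\Div b_--n)\,v\cdot\nu\,.
\]
The function $\mathcal R$ is continuous. Since $\nabla b_\pm$ takes values in $e^\perp$,
\[
\mathcal R(x,e)=(v\cdot e)(H_g-n)\,,\qquad\mathcal R(x,-e)=(v\cdot e)(\check H_g+n)\,,\qquad v\cdot e>0\,.
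\]
Let $\sigma_\e$ be the probability measure proportional to $(\e-g)_+^2\,\H^n\llcorner(B\cap\pa^*\Om)$. It concentrates at $x_0$ as $\e\to0^+$, and $0\le2\int\mathcal E\,d\sigma_\e\le\e\int\mathcal R\,d\sigma_\e$. So, along a subsequence, the distribution of $\nu$ under $\sigma_\e$ converges to $(1-\theta)\de_{e(x_0)}+\theta\de_{-e(x_0)}$ for some $\theta\in[0,1]$, and
\begin{equation}\label{two sheets}
(1-\theta)\big(H_g(x_0)-n\big)+\theta\big(\check H_g(x_0)+n\big)\ge0\,.
\end{equation}

Suppose now that $\Om$ is not $n$-mean convex. In suitable coordinates $x=(x',x_{n+1})$ centered at a point of $\pa\Om$, we find a closed ball $B$ centered at $0$ and a quadratic form $\varphi$ such that $g=x_{n+1}-\varphi(x')$ is positive on $(B\setminus\Om)\setminus\{0\}$ and $H_g(0)<n$. Consider the convex function
\[
f^*(p)=\max_{x\in B\setminus\Om}\big(p\cdot x'-g(x)\big)\,,\qquad p\in\R^n\,,
\]
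and its Legendre transform $f$. Then $g(x)\ge f(x')$ on $B\setminus\Om$, with equality at the maximizers. The maximizers tend to $0$ as $p\to0$, and lie on $\pa\Om$ for small $p$.

At a.e.\ small $p$ the function $f^*$ is twice differentiable, with Hessian $S\ge0$. The maximizer $x_p$ is then unique, and $x_p'=\nabla f^*(p)$. For $\de>0$ let $q_\de$ be the quadratic polynomial with value $f(x_p')$ and gradient $p$ at $x_p'$, and with Hessian $(S+\de\,{\rm Id})^{-1}$. By duality, $f>q_\de$ in a punctured neighborhood of $x_p'$. So \eqref{two sheets} applies to $g-q_\de$ at $x_p$. By ellipticity it gives $\tr(S+\de\,{\rm Id})^{-1}\le C$ for all $\de$, and thus $S$ is invertible.

By the area formula, the points $x_p'$ so obtained fill a set $T\subset\R^n$ of positive measure. Since $\H^n(\pa\Om\setminus\pa^*\Om)=0$, we can choose $p$ so that $x_p\in\pa^*\Om$ and $T$ has density one at $x_p'$. As $S$ is invertible, $f-q_1$ is comparable to $|x'-x_p'|^2$ near $x_p'$. Let $\tilde g=g-q_1$. Near $x_p$ we then have $\tilde g\ge c|x'-x_p'|^2$ outside $\Om$, and $\tilde g\le C|x'-x_p'|^2$ at the maximizers lying over $T$. Consequently the measures $\sigma_\e$ built from $\tilde g$ satisfy
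\[
\sigma_\e\le C\,\e^{-n/2}\,\H^n\llcorner\big(\pa^*\Om\cap B_{C\sqrt\e}(x_p)\big)\,.
\]
Thus the distribution of $\nu$ under $\sigma_\e$ concentrates at $\nu(x_p)$. This vector points along $\nabla\tilde g(x_p)$, because $\{\tilde g<0\}\subset\Om$ near $x_p$. So $\theta=0$ in \eqref{two sheets}. Since $q_1$ is convex,
\[
n\le H_{\tilde g}(x_p)\le\tr\big(\nabla^2F(\nabla\tilde g(x_p))\,\nabla^2g\big)\,.
\]
The right-hand side tends to $H_g(0)<n$ as $p\to0$, a contradiction.

\medskip
\noindent\emph{Local minimizers}: Dilate $\Om$ so that $P_F(\Om)=(n+1)|\Om|$. Suppose that $G\Delta\Om$ has small volume and lies within distance $r_0/2$ of $\pa^*\Om$. The dilation of $G$ with volume $|\Om|$ is then an admissible competitor, up to a null set. Hence $P_F(G)\ge P_F(\Om)\,(|G|/|\Om|)^{n/(n+1)}$, and by Taylor's formula
\begin{equation}\label{almost min}
J(G)\ge J(\Om)-C\,|G\Delta\Om|^2\,.
\end{equation}
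Comparison with $\Om\cup B_r(x)$ and $\Om\setminus B_r(x)$ gives \eqref{density}, as in \cite[Theorem 21.11]{Ma1}. So we may take $\Om$ normalized.

If $G\subset a+\Om$ with $|a|$ small, then $|G\setminus\Om|\le C|a|$. By submodularity of $P_F$ and by \eqref{almost min},
\[
J(G\cap\Om)\le J(G)+J(\Om)-J(G\cup\Om)\le J(G)+C|a|^2\,.
\]
Given $\Om_r\subset G\cc\Om$ and $b\in B_r$, intersect $G$ successively with $kb/N+\Om$ for $k=1,\dots,N$. This does not affect $\Om_r$, and it increases $J$ by at most $C|b|^2/N$. Letting $N\to\infty$ we obtain \eqref{slide} within the class of characteristic functions. Then \eqref{outward} follows as in step three.

So $\Om$ is a union of disjoint Wulff shapes $c_i+{\rm int}\,K$ with negligible boundary overlaps. If there are at least two, replace each $c_i$ by $(1+t)c_i$, and give two of the shapes the radii $(1\pm t)^{1/(n+1)}$. For small $t>0$ the new shapes are disjoint and their union is an admissible competitor. Its energy is smaller, by strict concavity of $s\mapsto s^{n/(n+1)}$. Hence there is only one Wulff shape.
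\end{proof}

\begin{remark}\label{rmk tetra}
For a general convex integrand our proof of \eqref{density} breaks down. Let $K\subset\R^3$ be the tetrahedron with vertices $(\pm1,0,1)$ and $(0,\pm1,-1)$. Let $\pi$ be uniformly distributed on the four elements
\[
\big((\pm1,0,1),(0,\pm2,1)\big)\,,\qquad\big((0,\pm1,-1),(\pm2,0,-1)\big)
\]
of $\Gamma$, with matching signs in each pair. Then $A_\pi p=((p_1-p_2)(e_1-e_2),0)$. This matrix has rank one, so Theorem \ref{thm dgpr} does not apply.
\end{remark}

\end{document}
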